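\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}_L}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title{On the non-displaceable almost toric fibers of $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract:} We determine all non-displaceable fibers in Wu's semi-toric system of $\CP^2$, and in Vianna's almost toric fibration of every Markov triple. Each of these tori is superheavy with respect to a symplectic quasi-state. In particular, a conjecture of Tonkonog and Vianna holds. We also obtain uncountably many linearly independent quasi-morphisms on $\Ham(\CP^n)$ for every $n\ge2$. The main tool is a version of spectral invariants in which the action is combined with the $\ell$-adic valuation of the coefficients.

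\vspace{2mm}
\noindent{\bf MSC Classification:} 53D12; 53D40}

\section{Introduction}

The aim of this paper is to decide which fibers of the toric degeneration models of $\CP^2$ can be displaced by a Hamiltonian isotopy. The first such model is the semi-toric system $\Phi:\CP^2\to P$ of Wu \cite{Wu}. When a line has area $2$, its polytope is
\[
P=\{(x_1,x_2)\in\R^2: x_1,x_2\ge0,\ x_1+4x_2\le4\}.
\]
The fiber over the vertex $(0,1)$ is $\RP^2$, and the fiber over an interior point $x$ is a Lagrangian torus $L(x)$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.35]
\draw (0,0)--(4,0)--(0,1)--cycle;
\draw[ultra thick] (0.667,0.667)--(0,1);
\fill (0.667,0.667) circle (1.3pt) node[below]{\scriptsize$(\frac23,\frac23)$};
\node[left] at (0,1) {\scriptsize$\RP^2$};
\begin{scope}[shift={(6.3,0.35)}]
\draw (-1.3,-0.45)--(1.3,-0.45)--(0,0.9)--cycle;
\draw[ultra thick] (0,0)--(0.85,-0.294);
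\draw[ultra thick] (0,0)--(0,0.55);
\draw[dashed] (0.85,-0.294)--(1.3,-0.45);
\draw[dashed] (0,0.55)--(0,0.9);
\draw[dashed] (-0.85,-0.294)--(-1.3,-0.45);
\node at (0.85,-0.294) {$\times$};
\node at (0,0.55) {$\times$};
\node at (-0.85,-0.294) {$\times$};
\fill (0,0) circle (1.3pt);
\node[left] at (-1.3,-0.45) {\scriptsize$1$};
\node[right] at (1.3,-0.45) {\scriptsize$2$};
\node[above] at (0,0.9) {\scriptsize$5$};
\end{scope}
\end{tikzpicture}
\caption{Non-displaceable fibers in $P$ and, schematically, in the triangle of the Markov triple $(1,2,5)$.}
\end{figure}

In the analogous system on $S^2\times S^2$, Fukaya, Oh, Ohta and Ono \cite{FOOO} found a whole segment of non-displaceable tori by bulk deformation. Wu expected the same in $\CP^2$. He proved that one fiber, the monotone torus $L(\frac23,\frac23)$, is superheavy and hence stably non-displaceable.

Tonkonog and Vianna \cite[Conjecture 1.1]{TV} conjectured that the tori $T_a=L(2a,1-a)$ are non-displaceable for $0<a\le\frac13$. They showed that bulk deformations by classes in $H^2(\CP^2;\Lambda_0)$ cannot detect this for $a<\frac13$. Using $\Z/8$ coefficients, they proved that $T_a$ cannot be displaced from the Clifford torus when $a\le\frac19$. The conjecture is listed as open in \cite{LZ}.

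We construct a symplectic quasi-state $\zeta_{\ell,s}$ on $\CP^n$ for every prime $\ell$ and every real $s\ge0$, and prove:

\begin{theorem}\label{thm:wu}
For $0\le s<\frac13$, the torus $L(\frac23-2s,\frac23+s)=T_{1/3-s}$ is superheavy with respect to $\zeta_{2,s}$. It is stably non-displaceable, and it cannot be displaced from the Clifford torus. The fibers over all other interior points of $P$ are displaceable.
\end{theorem}

The case $s=0$ is Wu's theorem, and the last sentence was known \cite{TV,LZ}.

Wu's system corresponds to the Markov triple $(1,1,2)$. For every solution of $p_1^2+p_2^2+p_3^2=3p_1p_2p_3$ in positive integers, Vianna \cite{Via} constructed an almost toric fibration $\pi:\CP^2\to\Delta$. Here $\Delta$ is a triangle whose vertices $V_i$ are labelled by the $p_i$. The monotone fiber lies over the origin, and there is one node $\nu_i$ on each open segment $(0,V_i)$. The nodes may be placed anywhere on these segments. It was suggested in \cite[Section 1.3]{TV} that tori between the origin and the nodes might be non-displaceable. Our main result settles this for every fiber, singular or not. Put
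\[
Y=\{0\}\cup\bigcup_{i:\,p_i\ge2}[0,\nu_i]\subset\Delta .
\]

\begin{theorem}\label{thm:markov}
For every Markov triple and every $x\in\Delta$, the following hold.
\begin{enumerate}[(1)]
\item If $x\in Y$, then $\pi^{-1}(x)$ is superheavy with respect to some $\zeta_{\ell,s}$. It is stably non-displaceable, and it cannot be displaced from the Clifford torus.
\item If $x\notin Y$, then $\pi^{-1}(x)$ can be displaced from itself and from the Clifford torus.
\end{enumerate}
\end{theorem}

The prime $\ell$ depends on the segment. The same method works in higher dimensions:

\begin{theorem}\label{thm:qm}
For every $n\ge2$ there is $s_0>0$ and a family of pairwise disjoint Lagrangian tori in $\CP^n$, indexed by $s\in[0,s_0)$, such that the torus with index $s$ is $\zeta_{2,s}$-superheavy. These quasi-states come from linearly independent, Hofer-Lipschitz, homogeneous quasi-morphisms on $\Ham(\CP^n)$.
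\end{theorem}

By contrast, Kawamoto \cite{Kaw} showed that the three quasi-morphisms given by the idempotents of $QH^*(\CP^2;\Lambda)$ coincide, answering a question recorded in \cite{Wu}.

The idea can be read from Wu's potential function. For the torus $T_{1/3-s}$, the critical point equations become $y_1y_2^2=1$ and $y_2^3=8T^{-3s}$. Over the usual Novikov field they have no solution of valuation zero when $s>0$. They do have one if the number $2$ is given valuation $s$. We turn this into a general criterion, Theorem \ref{thm:criterion}: the $\ell$-adic valuation of a rational critical point of the potential of a monotone torus locates a non-displaceable torus, which is usually not monotone. For Vianna's tori, the critical point is a product of powers of three pairwise coprime integers, one for each vertex. No virtual techniques are needed.

\begin{remark}
The closest earlier results use integer coefficients. Kawamoto and Shelukhin \cite{KS} showed that the spectral norm of $\CP^n$ over $\Z$ is unbounded for $n\ge2$. Jo and Kang \cite{JK} proved, among much else, that the hypersurfaces $\Phi^{-1}(\{x_2=h\})$, $\frac23\le h<1$, are heavy over $\Z$. Combined with probes and a Mayer--Vietoris argument, their theorem should give another proof of the non-displaceability in Theorem \ref{thm:wu}. Their disjoint sets are heavy for a single partial quasi-state, so none of them is superheavy for it. Their setting in $\CP^2$, a smooth divisor of degree at most two, does not cover the vertices with $p_i\ge5$.

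Our construction of quasi-states follows Entov and Polterovich \cite{EP1,EP2}, and our lower bound uses a version of Albers' map \cite{Alb,EP3}. That the valuation of a local system corresponds to moving a fiber is a basic principle of the toric Floer theory of Fukaya, Oh, Ohta and Ono. Kartal \cite{Kar} used $\ell$-adic coefficients in Floer theory for a different purpose.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and recalls the classical Floer theory that we use. Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$ with $\omega=\lambda c_1$ on $\pi_2(M)$, where $\lambda>0$. We only need $M=\CP^n$ and $M=\CP^2\times T^2$. In $\CP^n$ a line has area $(n+1)\lambda$, and for $\CP^2$ we take $\lambda=\frac23$.

\subsection{Lagrangian Floer theory and the potential function}\label{sub:potential}

Let $L\subset M$ be a monotone Lagrangian torus, so that $\omega=\frac\lambda2\mu$ on $\pi_2(M,L)$, where $\mu$ is the Maslov class. A \emph{toric chart} for $L$ is a symplectic embedding
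\[
\Big(\Omega\times\R^n/\Z^n,\ \sum dx_j\wedge d\theta_j\Big)\hookrightarrow M,\qquad 0\in\Omega\subset\R^n\text{ open},
\]
whose fiber over $0$ is $L$. We write $L_x$ for the fiber over $x$. The chart identifies $H_1(L;\Z)$ with $\Z^n$. For $\gamma\in\Z^n$ put $z^\gamma=\prod z_j^{\gamma_j}$.

The \emph{potential function} of $L$ is the Laurent polynomial
\[
W_L(z)=\sum_{\mu(\beta)=2}n_\beta z^{\partial\beta},
\]
where $n_\beta\in\Z$ counts holomorphic disks of class $\beta$ through a generic point of $L$. Changing the spin structure only changes signs of the variables, which will not matter.

We use the Hamiltonian model of the Floer complex of $L$. Take $G=\epsilon\kappa(x)f(\theta)$, where $f$ is Morse, $\kappa$ is a cut-off function equal to $1$ near $0$, and $\epsilon$ is small. The chords of $G$ from $L$ to $L$ are constant, at the critical points $y$ of $f$. So every Floer strip $u$ closes up to a disk with boundary on $L$.

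For a generic path $J_t$ of compatible almost complex structures, $CF_*(L)$ is the free $\Z[H_1(L)]$-module on the symbols $yq^m$, $m\in\Z$, with $\deg q=-2$. It has finite rank in each degree. The differential counts strips with weights $\pm z^{\partial u}q^{\mu(u)/2}$. Counting disks with one boundary puncture in the same way gives the unit, a cycle $\one\in CF_n(L)$. Substituting $z=\rho$, for $\rho\in(\Bbbk^\times)^n$ and a field $\Bbbk$, gives a complex $CF_*(L,\rho;\Bbbk)$.

\begin{theorem}[{\cite[Theorem 2.3]{FOOO}, \cite[Section 3.3]{BC}}]\label{thm:crit}
If $\rho\in(\Q^\times)^n$ is a critical point of $W_L$ and $\Bbbk$ is a field containing $\Q$, then $\one$ is not a boundary in $CF_*(L,\rho;\Bbbk)$.
\end{theorem}

The references show that the Floer homology over $\mathbb C$, a unital ring, is non-zero. The statement above follows because the complex is defined over $\Q$. See \cite{Zap} for orientations and for the comparison of the Hamiltonian and pearl models.

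\subsection{Symplectic quasi-states and Hamiltonian Floer theory}

A functional $\zeta:C^\infty(M)\to\R$ is a \emph{symplectic quasi-state} if it is monotone, satisfies $\zeta(1)=1$, is linear on the span of any two Poisson commuting functions, vanishes on functions with displaceable support, and is invariant under $\operatorname{Symp}_0(M)$.

A compact set $X$ is $\zeta$-\emph{superheavy} if $\zeta(H)\le\max_XH$ for all $H$. Since $\zeta(-H)=-\zeta(H)$, this is equivalent to $\zeta(H)\ge\min_XH$ for all $H$. Hence two $\zeta$-superheavy sets intersect, and they still do after one is moved by a Hamiltonian isotopy. We call $X$ \emph{stably non-displaceable} if $X\times S^1$ is non-displaceable in $M\times T^*S^1$.

For a non-degenerate Hamiltonian $H$, let $CF_*(H)$ be the Floer complex over $\Z$. Its generators are capped contractible orbits $\bar o=[o,D]$, with action
\[
\cA_H(\bar o)=\int_0^1H_t(o(t))\,dt-\int_D\omega .
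\]
By monotonicity there are finitely many generators in each degree. The PSS map identifies the homology with $QH_*(M;\Z)$, and the unit $[M]$ has degree $2n$. For $\CP^n$ we have
\[
QH_*(\CP^n;\Z)=\Z[h,T^{\pm1}]/(h^{n+1}-T),\qquad h^n=[pt],
\]
where $T$ lowers the degree by $2(n+1)$ and the action by $(n+1)\lambda$.

Write $H\#H'$ for the Hamiltonian generating the composed flow, and $\bar H_t=-H_{1-t}$. Time is reparametrized when needed to make Hamiltonians periodic. The following facts are standard \cite[Chapter 12]{MS}, \cite{Oh,Zap}. The bounds hold up to an arbitrarily small error.

\begin{enumerate}[(F1)]
\item The continuation map $CF(H')\to CF(H)$ has integer coefficients and raises the action by at most $\int\max(H_t-H'_t)\,dt$. The PSS map sends a class in $H_*(M;\Z)$ to an integral cycle of action at most $\int\max H_t\,dt$.
\item The product $CF(H)\otimes CF(H')\to CF(H\#H')$ has integer coefficients and induces the quantum product. The action of an output is at most the sum of the actions of the inputs.
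\item The complex $CF_{2n-*}(\bar H)$ is dual to $CF_*(H)$. Dual generators have opposite actions, and the pairing induces the intersection pairing.
\item For $H$ of mean zero, the set of actions depends only on the class of the flow in $\widetilde{\Ham}(M)$.
\end{enumerate}

\section{Almost toric systems of $\CP^2$}\label{sec:atf}

\subsection{Description of the systems}\label{sub:seeds}

We encode Vianna's triangles by \emph{seeds}. A seed consists of a Markov triple $(p_1,p_2,p_3)$ and primitive vectors $e_1,e_2,e_3\in\Z^2$ with
\[
p_1e_1+p_2e_2+p_3e_3=0,\qquad |\det(e_i,e_j)|=3p_k\quad\text{for }\{i,j,k\}=\{1,2,3\}.
\]
Its triangle $\Delta$ has vertices $V_i=\lambda e_i/p_i$. The \emph{initial seed} has $p_i=1$ and vectors $(-1,-1)$, $(2,-1)$, $(-1,2)$. Its triangle is the image of the standard moment map.

The \emph{mutation} at $i$ is given by
\begin{equation}\label{eq:mut}
p_i'=3p_jp_k-p_i,\qquad e_i'=-e_i,\qquad e_j'=e_j+3p_ke_i,
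\end{equation}
with the other data unchanged. Exchanging $j$ and $k$ changes the result by a linear shear. Let $\gamma\in\Z^2$ be the primitive covector with
\[
\langle e_i,\gamma\rangle=0,\qquad\langle e_j,\gamma\rangle=-3p_k,\qquad\langle e_k,\gamma\rangle=3p_j .
\]
The piecewise linear map $\tau(x)=x+\max(0,-\langle x,\gamma\rangle)e_i$ fixes the line $\R e_i$ and sends $\Delta$ onto the new triangle $\Delta'$.

We only consider seeds obtained from the initial one by mutations in which no index is used twice in a row. Every Markov triple arises in this way. At each step the new Markov number exceeds the three old ones, so $p_i\ge2$ exactly when the index $i$ has been used.

Choose nodes $\nu_i\in(0,V_i)$ and take the segments $[\nu_i,V_i]$ as branch cuts. This is the base diagram of an almost toric fibration $\pi:\CP^2\to\Delta$ \cite{Via}, \cite[Chapter 8]{Ev}. Over the star-shaped set $\Omega=\operatorname{int}\Delta\setminus\bigcup[\nu_i,V_i]$, it gives a toric chart for Vianna's monotone torus $\pi^{-1}(0)$.

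The initial diagram comes from the toric one by three nodal trades. A mutation slides $\nu_i$ through the origin to a point $\nu_i'\in(0,V_i')$ and then changes the branch cut, which replaces $\pi$ by $\tau\circ\pi$. These operations are local in the following sense \cite[Corollary 5.4 and Section 6]{Sym}; see also the proofs of \cite[Theorems 8.5 and 8.10]{Ev}, and \cite[Lemma 2.4]{BHS}.

\begin{prop}\label{prop:slide}
Suppose that the base diagrams of $\pi$ and $\pi'$ differ by nodal slides and trades along a union $\Sigma$ of segments. For every open set $U$ containing $\Sigma$ and the nodes, there is a symplectomorphism $\psi$ with $\pi'\circ\psi=\pi$ outside $\pi^{-1}(U)$.
\end{prop}

We take $U$ to be a thin regular neighborhood. Then $\psi$ also matches the preimages of the components of $U$.

\subsection{Displaceable fibers}

Let $O=\{[w_0:w_1:w_2]:|w_1|<|w_0|\}$. This open set misses the Clifford torus, and it is displaced by exchanging $w_0$ and $w_1$. Call a compact set \emph{small} if some symplectomorphism maps it into $O$. A small set has a small neighborhood. Symplectomorphisms of $\CP^2$ are Hamiltonian \cite{Gr}, so a small set can be displaced from itself and from the Clifford torus.

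\begin{prop}\label{prop:small}
If $x\in\Delta\setminus Y$, then $\pi^{-1}(x)$ is small.
\end{prop}

\begin{proof}
We use induction on the number of mutations, treating all positions of the nodes at once.

For the initial seed, $Y=\{0\}$. Over each non-zero point of the standard moment triangle, some inequality $|w_a|<|w_b|$ holds. A single such inequality also holds over a neighborhood of each segment $[\nu_i,V_i]$. The claim follows from Proposition \ref{prop:slide}, applied to the three nodal trades, and a permutation of the coordinates.

Now let $\pi'$ belong to a seed obtained by mutation at $i$, so that $p_i'\ge2$. Let $x'\notin Y'$ and $x=\tau^{-1}(x')$. For the previous seed, take a fibration $\pi$ with nodes $\nu_j=\tau^{-1}(\nu_j')$ and $\nu_k=\tau^{-1}(\nu_k')$. We claim that $\nu_i$ can be chosen so that
\begin{equation}\label{eq:avoid}
x\notin Y\cup[\nu_i,\nu_i'].
\end{equation}
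If $x\notin\R e_i$, any choice works, because $\tau$ maps $Y\setminus\R e_i$ onto $Y'\setminus\R e_i$. Otherwise $x=x'$ lies on $\R e_i$ but not on $[0,\nu_i']$. If $x\in(\nu_i',V_i']$, again any choice works. If $x\in(0,V_i]$, we choose $\nu_i\in(0,x)$. This proves the claim.

By induction $\pi^{-1}(x)$ is small. Apply Proposition \ref{prop:slide} to the slide along $[\nu_i,\nu_i']$. If $x$ is not a node, \eqref{eq:avoid} lets us take $U$ disjoint from $x$, so a symplectomorphism maps $\pi^{-1}(x)$ onto $\pi'^{-1}(x')$. If $x$ is $\nu_j$ or $\nu_k$, take the component of $U$ around $x$ so thin that its preimage lies in a small set. In both cases $\pi'^{-1}(x')$ is small.
\end{proof}

For completeness we include the corresponding known statement for Wu's system.

\begin{lemma}\label{lem:wudisp}
Let $x\in\operatorname{int}P$. Then $L(x)$ is displaceable unless $x_1+2x_2=2$ and $x_2\ge\frac23$.
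\end{lemma}

\begin{proof}
The horizontal segment through $x$ is a probe from either end. So $L(x)$ is displaceable unless $x$ is its midpoint \cite{McD}, that is, unless $x_1+2x_2=2$. Assume this equality, and let $x_2<\frac23$.

In suitable homogeneous coordinates \cite{OU,LZ}, the function $x_1+2x_2-2$ equals $2(|w_1|^2-|w_2|^2)/|w|^2$, and $\RP^2=\{|w_0^2+2w_1w_2|=|w|^2\}$. On the zero level of this function, the circle action that it generates is free except where $w_0w_1=0$. These exceptional points lie in $\RP^2$. The free part reduces to an open annulus with area coordinate $r=2|w_1|^2/|w|^2\in(0,1)$.

Since $x_2$ generates the residual circle action away from $\RP^2$, the torus $L(x)$ lies over the boundary of an embedded disk of area $x_2$ in this annulus. A compactly supported Hamiltonian isotopy moves the disk into $\{r<\frac23\}$. It lifts to an isotopy of $\CP^2$ which moves $L(x)$ into $O$.
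\end{proof}

\subsection{Computation of the critical points}

For Wu's monotone fiber, in the action coordinates of $P$, the potential is \cite[Section 5]{Wu}
\begin{equation}\label{eq:wupot}
W=z_1+z_2+z_1^{-1}z_2^{-4}+2z_2^{-2}.
\end{equation}
The point $\rho=(\frac14,2)$ is critical: there $z_1\partial_1W=\frac14-\frac14$ and $z_2\partial_2W=2-1-1$.

For Vianna's tori we use the wall-crossing formula. Given a scalar $a$ and $e=(e^1,e^2)\in\Z^2$, write $a^e=(a^{e^1},a^{e^2})$. Points of the algebraic torus are multiplied coordinatewise.

\begin{theorem}[{Pascaleff--Tonkonog \cite[Theorem 1.2 and Section 4]{PT}}]\label{thm:PT}
The monotone fiber of the initial seed has potential $z_1+z_2+z_1^{-1}z_2^{-1}$. Under the mutation \eqref{eq:mut}, the potentials of the monotone fibers are related by
\begin{equation}\label{eq:wall}
W'(z)=W\big(z\cdot(1+z^\gamma)^{e_i}\big).
\end{equation}
\end{theorem}

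We have written this in the coordinates of the base diagrams. The choice of basis can be checked as follows. In those coordinates, $\Delta$ is cut out by the inequalities $\lambda+\langle x,\delta\rangle\ge0$, where $\delta$ runs over the exponents of the potential \cite{Via}, \cite[Theorem B]{STV}. The recursion \eqref{eq:wall} preserves this property, because the substitution tropicalizes to $\tau^{-1}$. This determines the basis up to a lattice symmetry of $\Delta$. Such a symmetry fixes each vertex with $p_i\ge2$, since only the number $1$ can be repeated in a Markov triple. It therefore does not affect our argument.

We attach numbers $m_1,m_2,m_3$ to each seed. They are all $1$ for the initial seed, and the mutation at $i$ replaces $m_i$ by
\begin{equation}\label{eq:m}
m_i'=\frac{m_j^{3p_k}+m_k^{3p_j}}{m_i}.
\end{equation}
This is a cluster exchange relation, and the integrality below is a case of the Laurent phenomenon. We give a direct proof.

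\begin{prop}\label{prop:arith}
The $m_i$ are pairwise coprime positive integers, and $m_i\ge2$ whenever $p_i\ge2$. The point $\rho=m_1^{e_1}m_2^{e_2}m_3^{e_3}\in(\Q^\times)^2$ is a critical point of the potential of $\pi^{-1}(0)$.
\end{prop}

\begin{proof}
We show by induction that the $m_i$ are pairwise coprime positive integers with
\begin{equation}\label{eq:div}
m_a\mid m_b^{3p_c}+m_c^{3p_b}\qquad\text{for }\{a,b,c\}=\{1,2,3\}.
\end{equation}
Assume this, and mutate at $i$. Then $m_i'$ is an integer, and \eqref{eq:div} holds for $a=i$. By \eqref{eq:m}, a prime dividing $m_i'$ and one of $m_j,m_k$ would divide the other as well. So coprimality persists.

Modulo $m_j$ we have $m_im_i'\equiv m_k^{3p_j}$. Using $9p_jp_k=3p_i+3p_i'$, we get
\[
m_i^{3p_k}\big((m_i')^{3p_k}+m_k^{3p_i'}\big)\equiv m_k^{3p_i'}\big(m_k^{3p_i}+m_i^{3p_k}\big)\equiv0\pmod{m_j}.
\]
Since $m_i$ is invertible modulo $m_j$, this is \eqref{eq:div} for $a=j$. The case $a=k$ is symmetric.

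If $m_i\le m:=\max(m_j,m_k)$, then $m_i'>m^3/m_i\ge m$. No index is used twice in a row, so by induction every new number exceeds the three old ones. Hence $m_i\ge2$ once the index $i$ has been used.

Finally, $(1,1)$ is critical for the initial potential. After a mutation the new point is $\rho'=(m_i')^{-e_i}\,m_j^{e_j+3p_ke_i}\,m_k^{e_k}$, and
\[
1+(\rho')^\gamma=1+\frac{m_k^{3p_j}}{m_j^{3p_k}}=\frac{m_im_i'}{m_j^{3p_k}}\ne0.
\]
Thus $\rho'\cdot(1+(\rho')^\gamma)^{e_i}=\rho$. By \eqref{eq:wall} and the chain rule, $\rho'$ is critical for $W'$.
\end{proof}

\section{Floer theory with $\ell$-adic coefficients}\label{sec:ladic}

Fix a prime $\ell$ and a real number $s\ge0$. Let $v_\ell$ be the $\ell$-adic valuation on $\Q_\ell$, and put $v=s\,v_\ell$, with $v(0)=+\infty$. We use three properties: $v$ is non-archimedean, $v\ge0$ on $\Z$, and a series converges if the values of $v$ on its terms tend to $+\infty$.

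\subsection{Spectral invariants and the quasi-states}

For non-degenerate $H$, define the \emph{level} of a chain in $CF_k(H)\otimes\Q_\ell$ by
\[
\lev\Big(\sum a_{\bar o}\,\bar o\Big)=\max_{\bar o}\big(\cA_H(\bar o)-v(a_{\bar o})\big).
\]
For a non-zero homogeneous class $a\in QH_*(M;\Q_\ell)$, let $c(a,H)$ be the infimum of the levels of the cycles representing $a$. Put $c(H)=c([M],H)$. For $s=0$ these are the usual spectral invariants in characteristic zero.

\begin{lemma}\label{lem:proj}
Every subspace $Z\subset CF_k(H)\otimes\Q_\ell$ is the image of a linear projection $\Pi$ which does not increase levels. Consequently the infimum defining $c(a,H)$ is attained.
\end{lemma}

\begin{proof}
Choose $0\ne b\in Z$ and a generator $\bar o$ at which the level of $b$ is attained. The projection $\Pi_1(y)=(y_{\bar o}/b_{\bar o})b$ satisfies
\[
\lev\Pi_1(y)=\cA_H(\bar o)-v(y_{\bar o})\le\lev y .
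\]
So $1-\Pi_1$ does not increase levels either. By induction on $\dim Z$, there is a suitable projection $\Pi_2$ onto $Z\cap\ker\Pi_1$. Take $\Pi=\Pi_1+\Pi_2(1-\Pi_1)$.

If $Z$ is the space of boundaries, then $(1-\Pi)y$ depends only on the class of the cycle $y$. It therefore has the least level in that class.
\end{proof}

\begin{lemma}\label{lem:spec}
The invariants $c(a,\cdot)$ extend continuously to all Hamiltonians, and have the following properties.
\begin{enumerate}[(1)]
\item $\int\min(H_t-H_t')\,dt\le c(a,H)-c(a,H')\le\int\max(H_t-H_t')\,dt$.
\item $c(a*b,H\#H')\le c(a,H)+c(b,H')$ if $a*b\ne0$.
\item $c(a,0)\le0$ for non-torsion $a\in H_*(M;\Z)$, and $c(0)=0$.
\item $c(a,H)$ depends only on the class of the flow in $\widetilde{\Ham}(M)$ and on the mean of $H$. Also $c(H\circ\psi)=c(H)$ for every symplectomorphism $\psi$.
\item If the time-one map of $F$ displaces the support of $H$, then $c(H)\le c(F)+c(\bar F)$.
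\end{enumerate}
\end{lemma}

\begin{proof}
Since $v\ge0$ on $\Z$, an integer matrix which raises the action by at most $E$ also raises the level by at most $E$. The same holds for bilinear maps. So (F1) and (F2) give (1), the continuous extension, (2), and the first part of (3). By (2) we have $c(0)\le2c(0)$, which completes (3).

By Lemma \ref{lem:proj}, for non-degenerate $H$ the number $c(a,H)$ lies in the countable set $\{\cA_H(\bar o)\}+s\Z$. Hence it is constant in any continuous family of non-degenerate Hamiltonians with a fixed set of actions. With (F4) and (1), this gives the first part of (4). The degenerate case follows by composing with a small perturbation. A symplectomorphism identifies the Floer complexes and preserves the actions and $[M]$, which gives the second part.

For (5) we may assume that $F$ is non-degenerate. For $r\in[0,1]$, the Hamiltonian $F\#(rH)$ has the same periodic orbits and actions as $F$, and is non-degenerate. So $c(F\#H)=c(F)$. By (4) and (2), $c(H)\le c(\bar F)+c(F\#H)$.
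\end{proof}

\begin{prop}\label{prop:qs}
Let $M=\CP^n$. Then $\zeta_{\ell,s}(H)=\lim_{k\to\infty}c(kH)/k$ is a symplectic quasi-state, invariant under all symplectomorphisms. There is a Hofer-Lipschitz homogeneous quasi-morphism $Q_{\ell,s}$ on $\Ham(\CP^n)$ with $Q_{\ell,s}(\varphi_H)=\zeta_{\ell,s}(H)$ for autonomous $H$ of mean zero.
\end{prop}

\begin{proof}
The argument is that of \cite{EP1}, with levels in place of actions. Let $H$ be non-degenerate. The group $QH_{2n}$ has rank one, so each cycle $y$ of degree $2n$ represents $\eta(y)[M]$ for a linear functional $\eta$. By the definition of $c(H)$,
\[
-v(\eta(y))\le\lev y-c(H).
\]
Compose $\eta$ with a projection onto the cycles given by Lemma \ref{lem:proj}. This extends $\eta$ to all chains of degree $2n$, with the same inequality. By (F3), the extension is a cycle in $CF_0(\bar H)\otimes\Q_\ell$ which represents $\pm[pt]$ and has level at most $-c(H)$. Hence $c([pt],\bar H)\le-c(H)$.

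Put $E=(n+1)\lambda$. Since $h*[pt]=T[M]$, Lemma \ref{lem:spec}(2),(3) give $c(\bar H)-E\le c([pt],\bar H)$. So $c(H)+c(\bar H)\le E$, and by continuity this holds for all $H$. Together with $c(H)\le c(H\#H')+c(\bar H')$, it yields
\begin{equation}\label{eq:qm}
c(H)+c(H')-E\le c(H\#H')\le c(H)+c(H').
\end{equation}
Thus $c$, evaluated on Hamiltonians of mean zero, is a quasi-morphism on $\widetilde{\Ham}(\CP^n)$. Let $Q_{\ell,s}$ be its homogenization. It is Hofer-Lipschitz by Lemma \ref{lem:spec}(1).

By \eqref{eq:qm}, $\zeta_{\ell,s}$ is well defined and additive on Poisson commuting functions. With Lemma \ref{lem:spec}(1) this gives linearity on their span. Normalization, monotonicity and invariance follow from Lemma \ref{lem:spec}(1),(3),(4). The vanishing property follows from Lemma \ref{lem:spec}(5), applied to $\pm kH$.

It remains to descend to $\Ham(\CP^n)$. Let $H$ generate a loop, and let $F$ be a small Morse function with $n+1$ critical points. Then $CF(H\#F)$ and its homology both have rank $n+1$ over $\Z[T^{\pm1}]$, so the differential vanishes. Hence $[M]$ is represented by $\pm\bar o$ for a single generator $\bar o$, and $c(H\#F)$ does not depend on the coefficients or on $v$. Letting $F\to0$, we see that $Q_{\ell,s}$ agrees with the Entov--Polterovich quasi-morphism on $\pi_1\Ham(\CP^n)$. The latter vanishes there \cite{EP1}. A homogeneous quasi-morphism which vanishes on a central subgroup descends to the quotient.
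\end{proof}

The rest of this section proves the following criterion.

\begin{theorem}\label{thm:criterion}
Let $L\subset M$ be a monotone Lagrangian torus with a toric chart over $\Omega$, and let $\rho\in(\Q^\times)^n$ be a critical point of $W_L$. Put
\[
\xi=\big(v(\rho_1),\dots,v(\rho_n)\big),
\]
and suppose that $[0,\xi]\subset\Omega$. Then there is a constant $C$ such that
\begin{equation}\label{eq:heavy}
c(H)\ge\min_{L_\xi}H-C\qquad\text{for all }H\in C^\infty(M).
\end{equation}
In particular $L_\xi$ is non-displaceable. If $M=\CP^n$, it is $\zeta_{\ell,s}$-superheavy.
\end{theorem}

The last two assertions follow by applying \eqref{eq:heavy} to $kH$ with $k\to\infty$, and using Lemma \ref{lem:spec}(5) and Proposition \ref{prop:qs} respectively.

\subsection{An almost complex structure tamed by two forms}

The torus $L_\xi$ need not be monotone, but we can arrange that it bounds the same holomorphic disks as $L$. This is a global form of Fukaya's trick \cite{Fuk}. A related statement for disks of bounded area is obtained by neck-stretching in \cite[Section 2]{STV}.

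\begin{lemma}\label{lem:trick}
There are a diffeomorphism $\phi$ of $M$ with $\phi(L)=L_\xi$, and an $\omega$-compatible almost complex structure $J_0$, such that $\omega'=\phi^*\omega$ has the following properties.
\begin{enumerate}[(1)]
\item $\omega'=\omega$ on a neighborhood $N$ of $L$.
\item $[\omega']=[\omega]$, and $\omega'(\beta)=\omega(\beta)+\langle\xi,\partial\beta\rangle$ for every disk $\beta$ with boundary on $L$.
\item $\omega'$ tames $J_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\xi\ne0$. Write vectors of $\R^n$ as $r\xi+y$ with $y\perp\xi$. Let $g=g_1(r)g_2(y)$, where $g_1,g_2$ take values in $[0,1]$ and equal $1$ near $0$. We require that $g_1$ is supported in $(-\epsilon,1+\epsilon)$ with $g_1'>-1$, and that $g_2$ is supported near $0$. Since $[0,\xi]\subset\Omega$, we can arrange $\operatorname{supp}g\subset\Omega$. Then $1+\partial_\xi g>0$, so
\[
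\phi(x,\theta)=(x+g(x)\xi,\theta)
\]
extends by the identity to a diffeomorphism of $M$. We have $\omega'=\omega+d\big(g\sum\xi_jd\theta_j\big)$. This gives (1), and (2) follows from Stokes' theorem.

Let $A$ be the positive symmetric matrix whose inner product $(a,a')_A=a\cdot Aa'$ has quadratic form $r^2+R|y|^2$. Put $Ba=a+dg(a)\xi$. For $a=r\xi+y$,
\[
(Ba,a)_A=(1+\partial_\xi g)r^2+r\,dg(y)+R|y|^2 .
\]
If $R$ is large, this is positive definite at every point. Over $\operatorname{supp}g$ define $J_0(a,b)=(-A^{-1}b,Aa)$, where $a$ and $b$ are the $x$- and $\theta$-components of a tangent vector. This structure is $\omega$-compatible, and
\[
\omega'\big((a,b),J_0(a,b)\big)=(Ba,a)_A+(BA^{-1}b,A^{-1}b)_A>0
\]
for $(a,b)\ne0$. Extend $J_0$ to an $\omega$-compatible structure on $M$. Outside the preimage of $\operatorname{supp}g$ we have $\omega'=\omega$, so (3) holds.
\end{proof}

\subsection{Proof of the criterion}

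The map $\phi$ is a symplectomorphism from $(M,\omega',L)$ to $(M,\omega,L_\xi)$. So it suffices to prove $c(H)\ge\min_LH-C$ for the spectral invariants of $(M,\omega')$. From now on, Hamiltonian flows and actions refer to $\omega'$.

Fix a contractible $C^0$-neighborhood $\cU$ of $J_0$ consisting of almost complex structures tamed by both $\omega$ and $\omega'$. Define $CF_*(L)$ and $\one$ as in Section \ref{sub:potential}, using $\omega$-compatible structures in $\cU$ and Hamiltonian terms supported in $N$. Regularity can be achieved in this class, since every solution enters $N$ near the boundary of its domain. As $\omega'=\omega$ on $N$, the same equations are Floer equations for $\omega'$.

By Theorem \ref{thm:crit}, there is a linear functional $\eta:CF_n(L,\rho;\Q_\ell)\to\Q_\ell$ which vanishes on boundaries and has $\eta(\one)=1$. Its domain is finite-dimensional. All these data are fixed, and the constants $C_i$ below do not depend on $H$.

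\medskip\noindent\emph{Step 1: reduction.}
By Lemma \ref{lem:spec}(1) we may assume $\min_LH=0$. Let $\chi:M\to[0,1]$ vanish on $L$ and equal $1$ where $H\le-1$. Then $\chi H\le H+1$. After reparametrizing time, it is therefore enough to bound $c(H)$ uniformly from below for time-dependent $H$ which vanish on $L$ and vanish for $t\notin[\frac14,\frac34]$. Fix such an $H$, and a non-degenerate $H'$ with $|H'-H|\le1$.

\medskip\noindent\emph{Step 2: the moduli spaces.}
Let $S$ be the half-cylinder $(-\infty,0]\times\R/\Z$, with coordinates $(\sigma,t)$, minus the boundary point $(0,0)$. Fix a strip-like end at that point. Fix also a one-form $\alpha$ supported in $(-1,0]\times(-\frac14,\frac14)$, which restricts to zero on $\partial S$ and equals the standard time form far out on the strip-like end. Let $b(\sigma)$ decrease from $1$ to $0$ on $[-2,-1]$ and be constant elsewhere. Put
\[
K=\big(bH_t'+(1-b)H_t\big)dt+G\alpha .
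\]
The restriction of $K$ to $\partial S$ vanishes on $L$. The two summands have disjoint supports in $S$, so the curvature of $K$ is $b'(H'-H)\,d\sigma\wedge dt+G\,d\alpha$. Its integral norm is bounded independently of $H$.

Choose $\omega'$-tame almost complex structures parametrized by $S$. We require that they lie in $\cU$ along $\partial S$, and agree on the two ends with the families used for $CF(H')$ and $CF(L)$. After a small compactly supported perturbation of $K$, all solutions of
\[
(du-X_K)^{0,1}=0,\qquad u(\partial S)\subset L,
\]
are regular. A solution of finite energy converges to an orbit $o$ of $H'$ on the cylindrical end, and to a critical point $y$ of $f$ on the strip-like end. A capping $\bar o=[o,D]$ turns it into a disk $\beta=D\#u$ with boundary on $L$. The energy identity and Lemma \ref{lem:trick}(2) give
\begin{equation}\label{eq:energy}
0\le E(u)\le\cA_{H'}(\bar o)+\omega'(\beta)+C_1
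=\cA_{H'}(\bar o)+\tfrac\lambda2\mu(\beta)+\langle\xi,\partial u\rangle+C_1 .
\end{equation}
Gromov--Floer compactness thus applies to solutions with given $\bar o$, given $\mu(\beta)$, and $\langle\xi,\partial u\rangle$ bounded above.

A sphere bubble has positive $\omega'$-area, which equals its $\omega$-area. A disk bubble is holomorphic for a structure in $\cU$, so it has positive $\omega$-area too. Since $M$ and $L$ are monotone for $\omega$, and $L$ is orientable, each bubble lowers the expected dimension of the remaining configuration by at least two. The remaining components are regular. Hence no bubbling occurs in moduli spaces of dimension at most one. The same holds for parametrized moduli spaces.

\medskip\noindent\emph{Step 3: the chain map.}
Let $\cR$ be the ring of series $\sum n_\gamma z^\gamma$, with $n_\gamma\in\Z$ and $\gamma\in H_1(L)$, which for each real $R$ have only finitely many non-zero terms with $\langle\xi,\gamma\rangle\le R$. Define
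\[
\Theta(\bar o)=\sum_{u\text{ rigid}}\pm z^{\partial u}\,y\,q^{\mu(\beta)/2}.
\]
This map lowers the degree by $n$. So $\mu(\beta)$ is determined by $\bar o$ and $y$, and by Step 2 the coefficients lie in $\cR$. The ends of the one-dimensional moduli spaces are given by breaking off a Floer cylinder or a Floer strip. For each boundary class $\gamma$ these spaces are compact up to such breaking. Therefore $\Theta:CF_*(H')\to CF_{*-n}(L)\otimes\cR$ is a chain map.

Let $Z_0\in CF_{2n}(H')$ be the PSS cycle of $[M]$, which counts rigid planes with a cylindrical end. Glue this plane to $S$ along a neck of finite length. Then deform the resulting data on the disk with one boundary puncture to the data defining $\one$. During the deformation we keep the strip-like end fixed, the almost complex structures $\omega'$-tame and in $\cU$ along the boundary, and the boundary restriction of the Hamiltonian term zero on $L$. The energy is at most $\omega'(\beta)$ plus a constant independent of the parameter. So Step 2 applies to the parametrized moduli spaces, and they show that
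\begin{equation}\label{eq:unit}
\Theta(Z_0)-\one\quad\text{is a boundary in }CF_*(L)\otimes\cR .
\end{equation}

\medskip\noindent\emph{Step 4: evaluation at $\rho$.}
By the definition of $\xi$, we have $v(\rho^\gamma)=\langle\xi,\gamma\rangle$. Hence every series in $\cR$ converges in $\Q_\ell$ at $z=\rho$, and evaluation is a ring homomorphism $\cR\to\Q_\ell$. We obtain a chain map
\[
\Theta_\rho:CF_*(H')\otimes\Q_\ell\to CF_{*-n}(L,\rho;\Q_\ell).
\]
By \eqref{eq:unit}, $\eta\Theta_\rho(Z)=1$ for every cycle $Z$ representing $[M]$.

Let $\bar o$ have degree $2n$. Only the finitely many generators $yq^{\mu(\beta)/2}$ of degree $n$ occur in $\Theta(\bar o)$. So $\mu(\beta)$ is bounded independently of $H$, and \eqref{eq:energy} gives $v(\rho^{\partial u})\ge-\cA_{H'}(\bar o)-C_2$ for every $u$ that is counted. It follows that
\[
v\big(\eta\Theta_\rho(\bar o)\big)\ge-\cA_{H'}(\bar o)-C_3 .
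\]
For any cycle $Z=\sum a_{\bar o}\bar o$ representing $[M]$, we conclude that
\[
0=v\big(\eta\Theta_\rho(Z)\big)\ge\min_{\bar o}\big(v(a_{\bar o})-\cA_{H'}(\bar o)\big)-C_3=-\lev Z-C_3 .
\]
Thus $c(H')\ge-C_3$, and $c(H)\ge-C_3-1$. This proves Theorem \ref{thm:criterion}. \qed

\section{Completion of the proof}\label{sec:end}

We begin with two consequences of Theorem \ref{thm:criterion}.

First, the potential of the Clifford torus has the critical point $(1,1)$, whose valuation is zero for all $\ell$ and $s$. So the Clifford torus is superheavy for every $\zeta_{\ell,s}$. No $\zeta_{\ell,s}$-superheavy subset of $\CP^2$ can be displaced from it.

Second, every torus $L_\xi\subset\CP^2$ provided by the theorem is stably non-displaceable. Indeed, if $L_\xi\times S^1$ were displaceable in $\CP^2\times T^*S^1$, a cut-off would displace it in $\CP^2\times T^2$, for a torus $T^2$ of large area and an essential circle $S^1\subset T^2$. But $L\times S^1$ is monotone there. For a product almost complex structure its disks are constant in the second factor, so its potential is $W_L$. Theorem \ref{thm:criterion}, applied to the critical point $(\rho,1)$, gives a contradiction.

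\begin{proof}[Proof of Theorem \ref{thm:wu}]
Use the toric chart over $\operatorname{int}P$, centered at $(\frac23,\frac23)$, and the critical point $\rho=(\frac14,2)$ of \eqref{eq:wupot}. For $\ell=2$ we get $\xi=(-2s,s)$. The segment $[0,\xi]$ lies in the chart when $s<\frac13$. So $L(\frac23-2s,\frac23+s)$ is $\zeta_{2,s}$-superheavy, and the two observations above apply to it. The last assertion is Lemma \ref{lem:wudisp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markov}]
Part (2) is Proposition \ref{prop:small}. For (1), let $\rho$ be the critical point from Proposition \ref{prop:arith}. Taking $s=0$ settles the case $x=0$.

Suppose that $p_i\ge2$. Then $m_i\ge2$, and we choose a prime $\ell\mid m_i$. This prime divides neither $m_j$ nor $m_k$, so
\[
\xi=s\,v_\ell(m_i)\,e_i .
\]
Every $x\in[0,\nu_i)$ has this form for some $s\ge0$, and $[0,x]\subset\Omega$. Hence $\pi^{-1}(x)$ is $\zeta_{\ell,s}$-superheavy and stably non-displaceable.

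It remains to treat $x=\nu_i$. Choose $s$ with $\xi=\nu_i$, and let $U_i$ be a small disk around $\nu_i$. Slide the node towards $V_i$ inside $U_i$. In the new fibration the fiber over $x$ is a torus, to which the previous paragraph applies. By Proposition \ref{prop:slide}, a symplectomorphism maps this torus into $\pi^{-1}(U_i)$. So every neighborhood of $\pi^{-1}(\nu_i)$ contains a $\zeta_{\ell,s}$-superheavy, stably non-displaceable torus. Shrinking the neighborhood shows that the compact set $\pi^{-1}(\nu_i)$ has both properties.

In all cases, the statement about the Clifford torus follows from the first observation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
By \cite[Theorem 1.4]{PT} with $k=2$, there is a monotone torus $L\subset\CP^n$ with potential
\[
W=z_2^{-1}+\dots+z_n^{-1}+(1+z_2/z_1)^2\,z_1z_2\cdots z_n .
\]
At $\rho=(\frac12,\frac12,1,\dots,1)$ the last term equals $1$. There we find $z_1\partial_1W=1-1$, $z_2\partial_2W=-2+2$, and $z_j\partial_jW=-1+1$ for $j\ge3$. So $\rho$ is critical.

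A Weinstein neighborhood of $L$ gives a toric chart over a ball. For $\ell=2$ we have $\xi=(-s,-s,0,\dots,0)$, which lies in this ball for all $s$ below some $s_0>0$. The corresponding tori are pairwise disjoint, and Theorem \ref{thm:criterion} shows that they are $\zeta_{2,s}$-superheavy.

Given finitely many values of $s$, there is a function $H$ of mean zero which takes any prescribed constant values on the corresponding tori. By superheaviness, these constants are the numbers $\zeta_{2,s}(H)=Q_{2,s}(\varphi_H)$. Hence the $Q_{2,s}$ are linearly independent.
\end{proof}

\begin{remark}
The recursion \eqref{eq:m} starts as follows.
\[
\begin{array}{c|c}
(p_1,p_2,p_3)&(m_1,m_2,m_3)\\\hline
(1,1,2)&(1,1,2)\\
(1,5,2)&(1,\,3^2,\,2)\\
(1,5,13)&(1,\,3^2,\,5\cdot73)\\
(29,5,2)&(113\cdot4993,\,3^2,\,2)
\end{array}
\]
The prime $2$ detects the tori leading to $\RP^2$, and the prime $3$ detects those leading to the vertex with Markov number $5$. We do not know whether every prime divides one of the numbers $m_i$. Nor do we know whether $\zeta_{\ell,s}$ on $\CP^2$ depends on $s$ for every prime $\ell$.
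\end{remark}

\end{document}
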